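\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}

\def\OO{{\mathcal O}}
\def\F{\mathcal{F}}
\def\G{\mathcal{G}}
\def\I{\mathcal{I}}
\def\l{{\underline l}}
\def\ch{\mathrm{ch}}
\def\D{\mathrm{D}^b}
\def\HH{{\mathbb H}^-}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{corollaryalpha}[theoremalpha]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\numberwithin{equation}{section}

\begin{document}

\title[Basepoint-freeness thresholds and algebraic classes]{Basepoint-freeness thresholds and algebraic classes on abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Riemann-Roch gives the lower bound $\chi^{-1/g}$ for the basepoint-freeness threshold of a polarized complex abelian variety of dimension $g$. We prove that this bound is attained up to a factor $1+\epsilon$, unless the variety carries a non-zero integral algebraic class of intermediate codimension and of norm $O(\epsilon^{1-g})$. The analogous statement holds for the ideal of any finite subscheme. In particular we determine the threshold, with a power-saving error term, for every primitively polarized abelian variety whose Hodge ring is generated by the polarization, whatever its type.
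\end{abstract}

\maketitle

\setlength{\parskip}{.1 in}

\section*{Introduction}

In \cite{jp} Z. Jiang and G. Pareschi attach to a polarized abelian variety $(A,\l)$ the real number
\[\beta(\l)=\inf\{x\in\mathbb Q\>|\> h^1_{\I_p}(x\l)=0\},\]
where $h^1_{\I_p}$ is the first cohomological rank function of the ideal of a point. This \emph{basepoint-freeness threshold} controls base points and multiplication maps of sections (\emph{loc. cit.}), as well as higher syzygies (Caucci, \cite{caucci}). They raise the problem of computing or estimating it for primitive polarizations.

Let $g=\dim A$. The Hilbert polynomial of $\I_p$ is $\chi(\l)x^g-1$, so that
\[\beta(\l)\ge \chi(\l)^{-1/g}.\]
The purpose of this paper is to show that only algebraic cycles can keep $\beta(\l)$ away from this bound, and to quantify this fact.

More generally, let $Z\subset A$ be a finite subscheme of length $\ell$, and let
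\[x_Z=(\ell/\chi(\l))^{1/g}\]
be the positive root of the Hilbert polynomial of $\I_Z$. We measure cohomology classes with the norm $|\cdot|_{x_Z\l}$ of the flat metric whose K\"ahler class is $x_Z\l$. When $Z$ is a point this is the metric of the polarization, rescaled to volume one. As in \cite[\S5]{jp}, $V^i$ denotes the cohomological support locus of a $\mathbb Q$-twisted sheaf (see \S1).

\begin{theoremalpha}\label{main}
For each $g\ge 2$ there is a constant $C$ with the following property. Let $(A,\l)$ be a polarized complex abelian variety of dimension $g$, let $Z$ be a non-empty finite subscheme and let $0<\epsilon\le 1$. Then at least one of the following holds.

\noindent \emph{(1)} For $x\in\mathbb Q$,
\begin{align*}
V^0(\I_Z\langle x\l\rangle)=\emptyset&\quad\hbox{if }\ x\le(1-\epsilon)x_Z,\\
V^1(\I_Z\langle x\l\rangle)=\emptyset&\quad\hbox{if }\ x\ge(1+\epsilon)x_Z.
\end{align*}

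\noindent \emph{(2)} For some $0<j<g$ there is a non-zero class $\gamma\in H^{2j}(A,\mathbb Z)$, which is a rational combination of classes of subvarieties, such that
\[|\gamma|_{x_Z\l}\le C\epsilon^{1-g}.\]
\end{theoremalpha}

In case (1) the cohomological rank functions of $\I_Z$, for $x>0$ outside a small interval, are the positive and the negative part of the Hilbert polynomial. For a point this gives $\beta(\l)\le(1+\epsilon)\chi(\l)^{-1/g}$.

The constant $C$ does not depend on the degree or on the type of $\l$. Therefore all types can be considered together, by writing $A=\mathbb C^g/\Lambda$ with $\Lambda$ of covolume one and $\l$ proportional to the standard K\"ahler form.

\begin{corollaryalpha}\label{limit}
Let $(A_k,\l_k)$ be a sequence of polarized abelian varieties whose lattices, normalized as above, converge to a lattice $\Lambda$. Assume that the complex torus $\mathbb C^g/\Lambda$ has no non-zero Hodge classes of degree $2j$ for $0<j<g$. Then $\beta(\l_k)\chi(\l_k)^{1/g}\rightarrow 1$.
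\end{corollaryalpha}

\noindent{\bf Application to Hodge generic abelian varieties. } We will say that $(A,\l)$ is \emph{Hodge generic} if its ring of rational Hodge classes is generated by $\l$. This property is invariant under isogeny. It holds whenever the Mumford-Tate group is $\mathrm{GSp}_{2g}$, for example when $g$ is odd and $\mathrm{End}\,A=\mathbb Z$ (\cite{ribet}). If $\l$ has type $(d_1,\dots,d_g)$ we set
\[\rho(\l)=\min\Bigl\{\frac{d_1}{\chi(\l)^{1/g}},\ \frac{\chi(\l)^{1/g}}{d_g}\Bigr\}^{\frac1{g-1}}.\]

\begin{theoremalpha}\label{generic}
For each $g\ge2$ there is a constant $C$ such that, for every Hodge generic $(A,\l)$ of dimension $g$,
\[1\ \le\ \beta(\l)\,\chi(\l)^{1/g}\ \le\ 1+C\rho(\l).\]
In particular, if $\l$ is primitive,
\[\beta(\l)=\chi(\l)^{-\frac1g}\Bigl(1+O\bigl(\chi(\l)^{-\frac1{g(g-1)}}\bigr)\Bigr).\]
Moreover item \emph{(1)} of Theorem \ref{main} holds for all subschemes of length $\ell$ as soon as $C\ell\rho(\l)<\epsilon\le 1$.
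\end{theoremalpha}

The closest earlier results are of three kinds. For surfaces, Lahoz and Rojas describe cohomological rank functions by means of Bridgeland stability (\cite{lr}), and Rojas computes $\beta(\l)$ exactly when the Picard number is one (\cite{rojas}, see also \cite{ito4}). In arbitrary dimension, Ito proves that $\beta(\l)\le 1/\lfloor d^{1/g}\rfloor$ for the general abelian variety of type $(1,\dots,1,d)$ (\cite{ito2}), and he bounds $\beta(\l)$ for the general member of any type (\cite{ito3}). These bounds are obtained by specialization, so they do not identify the abelian varieties satisfying them. Finally, multiplier ideals give bounds valid for individual abelian varieties (Ito \cite{ito1}, Jiang \cite{jiang}). Such bounds are at least $g/(\l^g)^{1/g}$, which exceeds $\chi(\l)^{-1/g}$ by the factor $g/(g!)^{1/g}$. Theorems \ref{main} and \ref{generic} apply to individual abelian varieties and have the optimal main term.

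\noindent{\bf Application to linear systems. } In classical terms Theorem \ref{generic} is a maximal rank statement.

\begin{corollaryalpha}\label{classical}
Fix $g\ge 2$ and $0<\epsilon<1$. Apart from finitely many types, the following hold for every Hodge generic abelian variety $A$ of dimension $g$ with a primitive ample line bundle $L$.

\noindent\emph{(a)} Let $a,b$ be positive integers and let $W$ be any coset of the group $A[b]$ of $b$-torsion points. The map $H^0(L^a)\rightarrow H^0(L^a_{|W})$ is injective if $h^0(L^a)\le(1-\epsilon)b^{2g}$ and surjective if $h^0(L^a)\ge(1+\epsilon)b^{2g}$.

\noindent\emph{(b)} Let $V$ be an ample simple semihomogeneous bundle. If $h^0(V)\ge(1+\epsilon)\,\mathrm{rk}\,V$ then $V$ is globally generated. If $h^0(V)\le(1-\epsilon)\,\mathrm{rk}\,V$ then its non-zero sections vanish nowhere.

\noindent\emph{(c)} $L$ satisfies property $(N_p)$ if $h^0(L)\ge(1+\epsilon)(p+2)^g$.
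\end{corollaryalpha}

We do not compute the exact value of $\beta(\l)$, and our constants are not explicit. An error term is unavoidable: in every dimension $g\ge 2$ there are infinitely many primitive types for which $\beta(\l)\chi(\l)^{1/g}-1$ is at least of the order of $\chi(\l)^{-1/g}$ (Proposition \ref{example}). Hence the exponent in Theorem \ref{generic} is optimal for $g=2$. We do not know the optimal exponent for $g\ge 3$.

The proof rests on the stability conditions constructed by C. Li on all projective manifolds (\cite{li}), after work of Liu (\cite{liu}) and of Li-Macr\`i-Perry-Stellari-Zhao (\cite{lmpsz}). These live near the large volume limit. By means of isogenies we move them as close as we wish to the point $x_Z$, where the central charge of $\I_Z$ vanishes. In Sections 2 and 3 we bound the whole Chern character of a semistable object by its central charge, with a constant depending only on $g$. In Section 4 we show that either $\I_Z$ stays semistable near $x_Z$, which gives (1), or a destabilizing object provides the class $\gamma$. The applications are found in Sections 5 and 6.

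Deducing vanishing theorems from wall-crossing is an idea of Arcara-Bertram (\cite{ab}) and Bayer-Bertram-Macr\`i-Toda (\cite{bbmt}). Isogenies are used to rescale stability conditions in \cite{bms} and \cite{li}. Masses are compared with dimensions of Ext groups in work of Ikeda (\cite{ikeda}) and of Halpern-Leistner and Robotis (\cite{hlr}). The support property for the whole Chern character is studied, for abelian threefolds, in \cite{opt}.

\section{Notation and background material}

We work over $\mathbb C$ and assume $g\ge 2$. The letter $C$ denotes positive constants depending only on $g$ (in Section 2, only on $n$), which may change from line to line. For an object $\F$ of a bounded derived category we set $h^*(\F)=\sum_i\dim H^i(\F)$, where $H^i$ is hypercohomology. Multiplication by $b$ on an abelian variety is denoted $\mu_b$. The lower half-plane is denoted $\HH$, and arguments of its points are taken in $(-\pi,0)$.

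\noindent - \emph{$\mathbb Q$-twists \emph{(\cite[\S5 and \S8]{jp})}. } Let $x\in\mathbb Q$ and let $f:B\rightarrow A$ be an isogeny such that $xf^*\l$ is an integral class. The condition $V^i(\F\langle x\l\rangle)=\emptyset$ means that $H^i(B,f^*\F\otimes N)=0$ for all line bundles $N$ of class $xf^*\l$. It does not depend on $f$, and it implies that $h^i_\F(x\l)=0$. If $x>\beta(\l)$ then $V^1(\I_p\langle x\l\rangle)=\emptyset$. Moreover $\beta(\l)\le 1$ and $\beta(k\l)=\beta(\l)/k$.

\noindent - \emph{Norms. } Let $\kappa$ be a K\"ahler class on $A$ and let $\chi(\kappa)=\int\kappa^g/g!$. Representing cohomology classes by constant forms, the flat metric defined by $\kappa$ gives a Euclidean norm $|\cdot|_\kappa$ on $H^*(A,\mathbb R)$, such that $|1|_\kappa=1$ and different degrees are orthogonal. It is preserved when both the class and $\kappa$ are pulled back via an isogeny. We have
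\begin{equation}\label{norms}
|a|_{t\kappa}=t^{-j}|a|_\kappa\ \ (a\in H^{2j}),\qquad |ae^{s\kappa}|_\kappa\le C|a|_\kappa\ \ (|s|\le1),\qquad \Bigl|\int a\kappa^k\Bigr|\le C\chi(\kappa)|a|_\kappa .
\end{equation}
We also recall that on a torus the Chern character takes values in integral cohomology.

\noindent - \emph{Stability conditions \emph{(\cite{bridgeland})}. } All stability conditions $\sigma=(\mathcal Z,\mathcal P)$ will be numerical and will satisfy the support property. The \emph{mass} $m_\sigma(\F)$ is the sum of the numbers $|\mathcal Z(\G)|$, where $\G$ runs over the Harder-Narasimhan (HN) factors of $\F$. It is subadditive in exact triangles (\cite[Prop. 3.3]{ikeda}). In a continuous family, the extremal phases and the logarithm of the mass vary continuously, uniformly with respect to the object (\cite[Prop. 8.1]{bridgeland}). In particular semistability is a closed condition, and over a compact connected set of parameters all masses are comparable up to a fixed constant.

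\begin{lemma}\label{local}
Let $\F\in\mathcal P(\phi)$. For $\sigma'$ close to $\sigma$, the HN factors of $\F$ with respect to $\sigma'$ belong to $\mathcal P(\phi)$.
\end{lemma}
\begin{proof}
This is well known. Break each of these factors into its HN factors for $\sigma$. The resulting $\sigma$-semistable objects have phases close to $\phi$, and their central charges add up to $\mathcal Z(\F)$. Hence such central charges are bounded. By the support property they belong to a fixed finite set, so the phases are equal to $\phi$ if $\sigma'$ is close enough to $\sigma$.
\end{proof}

\noindent - \emph{Stability conditions on abelian varieties. } Every stability condition on an abelian variety is invariant under translations and under tensor product with elements of $\mathrm{Pic}^0$ (\cite[Theorem 3.5.1]{pol}). All skyscraper sheaves $k(p)$ are stable of the same phase, and all line bundles are stable (\cite{flz}). If $f:B\rightarrow A$ is an isogeny and $(\mathcal Z,\mathcal P)$ is a stability condition on $B$, then
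\begin{equation}\label{descent}
\mathcal Z\circ f^*,\qquad \phi\mapsto\{\G\in\D(A)\>|\>f^*\G\in\mathcal P(\phi)\}
\end{equation}
is a stability condition on $A$. Indeed this is the stability condition induced on the category of $\ker f$-equivariant objects (\cite[\S2.2]{pol}, \cite{mms}).

\noindent - \emph{The stability conditions of Liu and Li. } Fix an elliptic curve $E$. Let $q:E^n\rightarrow\mathbb P^n$ be the quotient by $\{\pm1\}^n\rtimes S_n$ and let $H=q^*\OO(1)$. Its class $h$ is twice the product principal polarization.

\begin{theorem}\label{input}
\emph{(a) (\cite{lmpsz})} A stability condition on $E^n$ is determined by its central charge and by the phase of the skyscraper sheaves.

\noindent\emph{(b) (\cite{liu}, \cite{lmpsz}, \cite{li})} There is a continuous family $\{\sigma_w\}_{w\in\HH}$ of stability conditions on $E^n$ with central charges
\[\F\mapsto-\int_{E^n}\ch(\F)e^{wh},\]
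for which the skyscraper sheaves have phase $1$.

\noindent\emph{(c) (\cite{li})} Let $\iota:X\hookrightarrow\mathbb P^n$ be a smooth subvariety. There is a number $a_X$ such that, if $|\mathrm{Im}\,w|\ge a_X$, the functor $q^*\iota_*$ induces from $\sigma_w$ a stability condition on $X$. That is, the central charge of $\F$ is that of $q^*\iota_*\F$, and $\F$ is semistable of phase $\phi$ if and only if $q^*\iota_*\F$ is.
\end{theorem}

We refer also to \cite[\S2]{cf} for (b) and (c).

\section{Masses and cohomology on powers of an elliptic curve}

In this section we bound the cohomology of an object on $E^n$ by its mass $m_w:=m_{\sigma_w}$, uniformly with respect to $w$. Let $\Phi$ be the Fourier-Mukai transform of $E^n$, identified with its dual via the product polarization, and let $w_0=-i/2$.

\begin{lemma}\label{symmetries} For all $\F\in\D(E^n)$ and $w\in\HH$
\[m_w(\F\otimes H)=m_{w+1}(\F),\qquad m_w(\mu_{2*}\F)=m_{4w}(\F),\qquad m_{w_0}(\Phi\F)=m_{w_0}(\F).\]
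\end{lemma}
\begin{proof}
The polynomials $Q_\F(w)=\int\ch(\F)e^{wh}$ satisfy
\[Q_{\F\otimes H}(w)=Q_\F(w+1),\quad Q_{\mu_2^*\F}(4w)=4^nQ_\F(w),\quad Q_{\Phi\F}(w)=(2w)^nQ_\F\Bigl(-\frac1{4w}\Bigr).\]
In particular $Q_{\Phi\F}(w_0)=(-i)^nQ_\F(w_0)$. By Theorem \ref{input}(a), two stability conditions on $E^n$ with proportional central charges have the same HN filtrations. This gives the first and the third formula. Using (\ref{descent}), it also gives $m_{4w}(\mu_2^*\F)=4^nm_w(\F)$. The second formula follows, because $\mu_2^*\mu_{2*}\F$ is the direct sum of $4^n$ translates of $\F$.
\end{proof}

\begin{proposition}\label{masshom}
For each $R>0$ there is a constant $C_R$, depending only on $n$ and $R$, such that
\[h^*(\F\otimes H^k)\le C_R\,m_w(\F)\]
for all $\F\in\D(E^n)$, $k\in\mathbb Z$ and $w\in \HH$ with $|\mathrm{Im}\,w|\ge1$ and $|k-\mathrm{Re}\,w|\le R\,|\mathrm{Im}\,w|$.
\end{proposition}
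\begin{proof}
We first show that
\begin{equation}\label{base}
h^*(\F)\le C\,m_{w_0}(\F).
\end{equation}
The intersection of $n$ general divisors in $|H|$ is finite and reduced. Let $W$ be a translate of it containing the origin. For $\G\in\D(E^n)$, the derived tensor product $\G\otimes\OO_W$ is a direct sum of shifts of skyscraper sheaves, each of mass $1$. The Koszul resolution of $\OO_W$, the invariance under $\mathrm{Pic}^0$ and Lemma \ref{symmetries} yield
\[h^*(\G\otimes k(0))\le m_{w_0}(\G\otimes\OO_W)\le\sum_{j=0}^n\binom nj m_{w_0-j}(\G)\le C\,m_{w_0}(\G).\]
For $\G=\Phi\F$ this is (\ref{base}), by base change and Lemma \ref{symmetries}.

Now let $r$ be a power of $2$ such that $1\le|\mathrm{Im}\,w|/r^2\le4$. The point $w'=(w-k)/r^2$ lies in a compact subset of $\HH$ depending only on $R$. Let $\F'=\mu_{r*}(\F\otimes H^k)$. By (\ref{base}) and Lemma \ref{symmetries}
\[h^*(\F\otimes H^k)=h^*(\F')\le C\,m_{w_0}(\F')\le C_R\,m_{w'}(\F')=C_R\,m_w(\F).\qedhere\]
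\end{proof}

\section{A uniform support property on abelian varieties}

We start by bounding the Chern character of a complex in terms of the cohomology of its twists.

\begin{lemma}\label{chern}
There are constants $k_g$ and $C$ with the following property. Let $(B,\theta)$ be a principally polarized abelian variety of dimension $g$ and let $M$ be a symmetric line bundle of class $3\theta$. Then, for all $\F\in\D(B)$ and all integers $r\ge1$,
\[r^{2g}\,|\ch(\F)|_{r^2\theta}\le C\max_{|k|\le k_g}h^*(\F\otimes M^{r^2k}).\]
\end{lemma}
\begin{proof}
Since $\ch_j(\mu_{r*}\F)=r^{2g-2j}\ch_j(\F)$ and $\mu_r^*M=M^{r^2}$, replacing $\F$ with $\mu_{r*}\F$ we can assume that $r=1$.

Let $P$ be the Poincar\'e line bundle on $B\times B$, and consider the bilinear form
\[(a,b)\mapsto\int_{B\times B} p_1^*a\cdot p_2^*b\cdot\ch(P).\]
Different degrees are orthogonal for it. Writing $c_1(P)$ in a symplectic basis one sees that on $H^{2j}=\Lambda^{2j}H^1$ it is, up to sign, the form induced by the symplectic form of $H^1$. On real classes of type $(j,j)$, which are invariant under the complex structure, the latter coincides with the scalar product defined by $\theta$. The sign is $(-1)^{g-j}$, because the value on $(e^{s\theta},e^{t\theta})$ is $(st-1)^g$. As $\ch_j(\F^\vee)=(-1)^j\ch_j(\F)$, Riemann-Roch gives
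\begin{equation}\label{parseval}
|\ch(\F)|^2_\theta=(-1)^g\chi\bigl((\F^\vee\boxtimes\F)\otimes P\bigr)\le h^*\bigl((\F^\vee\boxtimes\F)\otimes P\bigr).
\end{equation}

All triples $(B,\theta,M)$ of dimension $g$ occur as fibres of a single family $\mathcal B\rightarrow S$, with $S$ affine of finite type (possibly disconnected). On $\mathcal B\times_S\mathcal B$ the line bundle $M\boxtimes M$ is ample, so its powers generate the perfect complexes as a thick subcategory. We apply this to the relative Poincar\'e bundle and restrict to the fibres. We get constants $k_g$ and $C$ such that, for every triple, $P$ is a direct summand of an iterated extension of at most $C$ shifts of line bundles $M^k\boxtimes M^k$ with $|k|\le k_g$. By the K\"unneth formula and Serre duality
\[h^*\bigl((\F^\vee\otimes M^k)\boxtimes(\F\otimes M^k)\bigr)=h^*(\F\otimes M^{-k})\,h^*(\F\otimes M^k).\]
The Lemma now follows from (\ref{parseval}).
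\end{proof}

Now let $(A,\l)$ be any polarized abelian variety of dimension $g$. We fix an isogeny $\psi:B\rightarrow A$ such that $\psi^*\l=c\,\theta$, where $\theta$ is principal and $c$ is a positive integer. We fix also $M$ as above and the embedding $\iota:B\hookrightarrow\mathbb P^n$ given by $|M|$. Note that $n=3^g-1$ depends only on $g$. Given a positive integer $m$, we set
\[f=\psi\circ\mu_m,\qquad \eta=\frac3{cm^2},\qquad\hbox{so that}\qquad c_1(M)=\eta f^*\l .\]
For $\G\in\D(A)$ and $\F\in\D(B)$ we consider the polynomials
\[P_\G(y)=\int_A\ch(\G)e^{y\l},\qquad P_\F(y)=\frac1{\deg f}\int_B\ch(\F)e^{yf^*\l}.\]
Thus $P_{f^*\G}=P_\G$. For any polynomial $Q$ we denote
\[\widetilde Q(y)=\int_{[0,1]^{n+1}}Q\bigl(y-\eta(s_0+\dots+s_n)\bigr)\,ds_0\cdots ds_n .\]
Clearly $\widetilde Q\rightarrow Q$ as $m\rightarrow\infty$. For $Q=y^g$ we have $\widetilde Q=\prod_{i=1}^g(y-\eta\xi_i)$, where the complex numbers $\xi_i$ depend only on $g$.

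\begin{proposition}\label{family}
Let $K\subset\HH$ be compact and connected. If $m$ is large enough there is a continuous family $\{\tau_y\}_{y\in K}$ of stability conditions on $B$ with central charges $\mathcal Z_y(\F)=-\widetilde P_\F(y)$, for which the skyscraper sheaves have phase $1$. We denote in the same way the stability conditions induced on $A$ by \emph{(\ref{descent})}. They have the following properties.

\noindent\emph{(a)} A line bundle on $B$ of class $uf^*\l$ is $\tau_y$-stable of phase
\[\phi_y(u)=1+\frac1\pi\sum_{i=1}^g\arg(y+u-\eta\xi_i).\]

\noindent\emph{(b)} If $y=s-it\in K$ and $\G\in\D(A)$ is $\tau_y$-semistable, then
\[\chi(\l)\,t^g\,\bigl|\ch(\G)e^{s\l}\bigr|_{t\l}\le C\,|\mathcal Z_y(\G)|.\]
\end{proposition}
\begin{proof}
Let $w=y/\eta$. For $m$ large we have $|\mathrm{Im}\,w|\ge\max\{a_B,1\}$ for all $y\in K$, so that Theorem \ref{input}(c) applies. The resulting family is continuous since $\{\sigma_w\}$ is. By Grothendieck-Riemann-Roch, denoting $\lambda=c_1(M)$,
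\[\int_{E^n}\ch(q^*\iota_*\F)e^{wh}=\deg q\int_B\ch(\F)\,e^{w\lambda}\Bigl(\frac{1-e^{-\lambda}}{\lambda}\Bigr)^{n+1}=\deg q\cdot\deg f\cdot\widetilde P_\F(y).\]
We define $\tau_y$ by dividing the central charge by $\deg q\cdot\deg f$. The skyscraper sheaves have phase $1$, because $q^*\iota_*$ takes them to sheaves of finite length.

\noindent(a) For $m$ large, $\phi_y$ is an increasing function on $\mathbb R$, with limits $1-g$ and $1$, and $\phi_y(u+\eta)-\phi_y(u)<2$ for all $u$. Let $N$ be a line bundle of class $uf^*\l$. Since $P_N(y)=\chi(\l)(y+u)^g$, the stable object $N\otimes M^k$ has phase $\phi_y(u+k\eta)+2e_k$ for some integer $e_k$. There are non-zero maps
\[N\otimes M^k\rightarrow N\otimes M^{k+1},\qquad N\otimes M^k\rightarrow k(p),\qquad k(p)\rightarrow N\otimes M^k[g].\]
The first one shows that $e_k$ is non-decreasing. The second one shows that $e_k\le0$ for $k\gg0$, and the third one that $e_k\ge0$ for $k\ll0$. Hence $e_k=0$ for all $k$.

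\noindent(b) Choose integers $k_0$ and $r\ge 1$ such that $|k_0-s/\eta|\le1$ and $r^2\le t/\eta\le4r^2$. Let $\F=f^*\G\otimes M^{k_0}$. As $\OO_{\mathbb P^n}$ is a direct summand of $q_*\OO_{E^n}$, Proposition \ref{masshom} with $R=k_g+1$ gives, for $|k|\le k_g$,
\[h^*(\F\otimes M^{r^2k})\le h^*\bigl(q^*\iota_*f^*\G\otimes H^{k_0+r^2k}\bigr)\le C\,m_w(q^*\iota_*f^*\G)\le C\deg f\cdot|\mathcal Z_y(\G)|.\]
Let $t'=r^2\eta/3$. Then $t/12\le t'\le t/3$ and $r^2\theta=t'f^*\l$. In particular $r^{2g}=\deg f\cdot\chi(\l)\,(t')^g$. Therefore Lemma \ref{chern} yields
\[\chi(\l)\,(t')^g\,\bigl|\ch(\G)e^{k_0\eta\l}\bigr|_{t'\l}\le C\,|\mathcal Z_y(\G)|.\]
Since $|s-k_0\eta|\le\eta\le t$, we conclude by (\ref{norms}).
\end{proof}

\section{Stability of ideals of finite subschemes}

The following result is a more precise form of Theorem \ref{main}.

\begin{theorem}\label{precise}
In the setting of Theorem \ref{main}, assume that item \emph{(1)} fails. Then there are an object $\G\in\D(A)$ and a complex number $y$ with $|y|=x_Z$ such that $P_\G$ has a non-zero coefficient in some degree different from $0$ and $g$, and
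\begin{align}
|\ch(\G)|_{x_Z\l}&\le C\epsilon^{1-g},\label{bound1}\\
x_Z^k\,|P^{(k)}_\G(y)|&\le C\ell\,\epsilon^{1-k}\qquad\hbox{for }\ 1\le k\le g.\label{bound2}
\end{align}
\end{theorem}
\begin{proof}
Let $x$ be a rational number for which item (1) fails. We set $\delta=\epsilon/(4g)$ and apply Proposition \ref{family} to the arc
\[K=\{x_Ze^{-i\alpha}\>|\>\delta\le\alpha\le2\}.\]
We take $m$ divisible by the denominator of $x$, and large enough for the approximations below. We write $\tau_\alpha$ and $\mathcal Z_\alpha$ for the stability condition and the central charge at the point $x_Ze^{-i\alpha}$. As $m\rightarrow\infty$ we have, uniformly on $K$,
\begin{equation}\label{approx}
\mathcal Z_\alpha(\I_Z)=\mathcal Z_\alpha(\OO_A)+\ell\ \longrightarrow\ \ell(1-e^{-ig\alpha}).
\end{equation}
Hence we can assume that $|\mathcal Z_\alpha(\I_Z)|\le2g\ell\alpha$. Let $U$ be the real vector space spanned by the monomials of degree $0$ and $g$.

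It is enough to find $\alpha\in[\delta,2]$ and a $\tau_\alpha$-semistable object $\G\in\D(A)$ such that
\begin{equation}\label{wanted}
|\mathcal Z_\alpha(\G)|\le2g\ell\alpha\qquad\hbox{and}\qquad P_\G\notin U.
\end{equation}
Indeed, write $y=x_Ze^{-i\alpha}=s-it$. Then $|s|\le x_Z$, $\ \alpha x_Z/3\le t\le x_Z$ and $\chi(\l)x_Z^g=\ell$. By (\ref{norms}) and Proposition \ref{family}(b)
\[|\ch(\G)|_{x_Z\l}\le C\,|\ch(\G)e^{s\l}|_{t\l}\le C\alpha^{1-g}\qquad\hbox{and}\qquad t^k\,|P_\G^{(k)}(s)|\le C\ell\alpha\quad\hbox{for all $k$}.\]
Since $|y-s|=t$, by Taylor's formula the last estimate holds also with $y$ in place of $s$. As $\alpha\ge\delta$, we get (\ref{bound1}) and (\ref{bound2}).

Therefore we assume that there is no object as in (\ref{wanted}). We will reach a contradiction in three steps. By Proposition \ref{family}(a) the phase of $\OO_A$ is smaller than $1$ and is uniformly close to $1-g\alpha/\pi$. Thus it is positive for $\alpha=\delta$ and negative for $\alpha=2$. Let $\alpha_0$ be its smallest zero. Then
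\begin{equation}\label{imaginary}
\mathrm{Im}\,\mathcal Z_\alpha(\I_Z)=\mathrm{Im}\,\mathcal Z_\alpha(\OO_A)>0\qquad\hbox{for }\ \alpha\in[\delta,\alpha_0).
\end{equation}

\noindent\emph{Step 1: $\I_Z$ is $\tau_\alpha$-semistable for $\alpha<\alpha_0$ close to $\alpha_0$.} The triangle
\[\OO_Z[-1]\rightarrow\I_Z\rightarrow\OO_A\]
shows that $\I_Z$ is $\tau_{\alpha_0}$-semistable of phase $0$. Its Jordan-H\"older factors are $\OO_A$, counted once, and $\ell$ objects of the form $k(p)[-1]$. By Lemma \ref{local}, for $\alpha$ close to $\alpha_0$ the HN filtration of $\I_Z$ is a filtration in the abelian category of $\tau_{\alpha_0}$-semistable objects of phase $0$. Exactly one HN factor has $\OO_A$ among its Jordan-H\"older factors, and by (\ref{imaginary}) its $\tau_\alpha$-phase is positive for $\alpha<\alpha_0$. Any other HN factor is of the form $\mathcal T[-1]$, with $\mathcal T$ a sheaf of finite length, and has phase $0$. Hence if $\I_Z$ were unstable, the projection onto the last HN factor would be a non-zero map $\I_Z\rightarrow\mathcal T[-1]$. There are no such maps.

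\noindent\emph{Step 2: $\I_Z$ is $\tau_\alpha$-semistable for all $\alpha\in[\delta,\alpha_0)$.} The set of $\alpha\in[\delta,\alpha_0)$ where this happens is closed and non-empty. We show that it is open. Let $\alpha$ be a point of this set and let $\G_1,\dots,\G_e$ be the HN factors of $\I_Z$ at a nearby point $\alpha'$. By Lemma \ref{local} they are $\tau_\alpha$-semistable of the same phase as $\I_Z$. Therefore $|\mathcal Z_\alpha(\G_i)|\le|\mathcal Z_\alpha(\I_Z)|\le 2g\ell\alpha$ and, by our assumption, $P_{\G_i}\in U$. By (\ref{imaginary}) the central charge $\mathcal Z_\alpha$ is injective on $U$. It follows that each $P_{\G_i}$ is a positive multiple of $P_{\I_Z}$, so that the numbers $\mathcal Z_{\alpha'}(\G_i)$ lie on the same ray. The $\tau_{\alpha'}$-phases of the $\G_i$'s are close to each other, hence they are equal. Thus $e=1$.

\noindent\emph{Step 3: vanishing.} By continuity and (\ref{imaginary}), the $\tau_\delta$-phase $\phi$ of $\I_Z$ lies in $(0,1)$. By (\ref{approx}) it is close to $\frac12-\frac{g\delta}{2\pi}$. Since $g\delta\le\frac14$ we get
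\[\frac14<\phi<\frac34.\]
Let $N$ be any line bundle on $B$ of class $xf^*\l$. Then $f^*\I_Z$ is $\tau_\delta$-semistable of phase $\phi$, while $N^{-1}$ is stable of a phase $\phi'$ which is independent of $N$ and is close to
\[1+\frac g\pi\arg(x_Ze^{-i\delta}-x).\]
If $x\le(1-\epsilon)x_Z$, the real part of $x_Ze^{-i\delta}-x$ is at least $\epsilon x_Z/2$, so its argument is at least $-2\delta/\epsilon=-1/(2g)$. Hence $\phi'>\frac34$ and
\[H^0(f^*\I_Z\otimes N)=\mathrm{Hom}(N^{-1},f^*\I_Z)=0.\]
If $x\ge(1+\epsilon)x_Z$, the real part is at most $-\epsilon x_Z$, so the argument is at most $-\pi+1/(4g)$. Hence $\phi'+g-1<\frac14$ and, by Serre duality,
\[H^1(f^*\I_Z\otimes N)^\vee=\mathrm{Hom}(f^*\I_Z,N^{-1}[g-1])=0.\]
In both cases this contradicts the choice of $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If (1) fails, let $\G$ be as in Theorem \ref{precise}. For some $0<j<g$ we have $\int\ch_j(\G)\,\l^{g-j}\ne0$. The class $\gamma=\ch_j(\G)$ is non-zero, integral and algebraic, and it satisfies (2) by (\ref{bound1}).
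\end{proof}

\begin{proof}[Proof of Corollary \ref{limit}]
Otherwise there is an $\epsilon>0$ such that, along a subsequence, item (2) of Theorem \ref{main} holds for $A_k$, with $Z$ a point. Choosing converging bases we identify all the lattices with $\mathbb Z^{2g}$, in such a way that the metrics and the complex structures converge. The corresponding classes $\gamma_k$ are integral and bounded, so along a further subsequence they are equal to a fixed $\gamma\ne0$. Being of type $(j,j)$ is a closed condition. Hence $\gamma$ is a Hodge class on $\mathbb C^g/\Lambda$, a contradiction.
\end{proof}

\section{Hodge generic abelian varieties}

\begin{proof}[Proof of Theorem \ref{generic}]
We begin with the last assertion. Assume that item (1) of Theorem \ref{main} fails for $Z$ and $\epsilon$. We must show that $\epsilon\le C\ell\rho$, where $\rho=\rho(\l)$. Let $\G$ and $y$ be as in Theorem \ref{precise}, and write
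\[Q(u):=\frac1\ell P_\G(x_Zu)=\sum_{j=0}^gb_ju^{g-j}.\]
The set $J=\{j\>|\>0<j<g,\ b_j\ne0\}$ is non-empty. Let $\nu$ be its cardinality. We will bound the coefficients $b_j$, $j\in J$, from above and from below.

Let $u_0=y/x_Z$, a complex number of modulus one. For $1\le k\le\nu+1$
\[\frac{u_0^k}{k!}\,Q^{(k)}(u_0)=\sum_{j\in J\cup\{0\}}\binom{g-j}{k}\,b_ju_0^{g-j}.\]
The matrix of this linear system is invertible. Indeed, by row operations it becomes $\bigl((g-j)^k\bigr)$, and the $\nu+1$ integers $g-j$ are distinct and positive. There are only finitely many such matrices, so (\ref{bound2}) yields
\begin{equation}\label{upper}
|b_j|\le C\epsilon^{-\nu}\qquad\hbox{for all }\ j\in J.
\end{equation}

On the other hand $\ch_j(\G)$ is an integral class and a rational multiple of $\l^j$. Writing $\l$ in a symplectic basis, we see that it is an integral multiple of $\l^j/(j!\,d_1\cdots d_j)$. Consequently $b_j$ is an integral multiple of $\binom gj/(x_Z^j\,d_1\cdots d_j)$. Setting
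\[v_j=\frac{d_1\cdots d_j}{\chi(\l)^{j/g}}\]
we obtain
\begin{equation}\label{lower}
|b_j|\ge\frac1{\ell\,v_j}\qquad\hbox{for all }\ j\in J.
\end{equation}
Since $d_1\le\dots\le d_g$, the sequence $\log v_j$ is convex. Moreover $v_0=v_g=1$. Thus $v_j\le 1$ and, for $0<j<g$,
\[v_j\le v_1^{\frac{g-j}{g-1}},\qquad v_j\le v_{g-1}^{\frac j{g-1}}.\]
By definition $\rho^{g-1}=\min\{v_1,v_{g-1}\}$. As $g-\min J\ge\nu$ and $\max J\ge\nu$, either $j=\min J$ or $j=\max J$ satisfies $v_j\le\rho^\nu$. For such $j$, (\ref{upper}) and (\ref{lower}) give $\epsilon^\nu\le C\ell\rho^\nu$. Hence $\epsilon\le C_0\ell\rho$ for a constant $C_0\ge1$ depending only on $g$, as required.

Now let $Z$ be a point. If $C_0\rho<1$ we get $\beta(\l)\chi(\l)^{1/g}\le1+C_0\rho$. If $C_0\rho\ge1$ we use instead the inequality $\beta(\l)\le1/d_1$, which gives
\[\beta(\l)\chi(\l)^{1/g}\le v_1^{-1}\le\rho^{1-g}\le C_0^g\,\rho.\]
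For the lower bound, note that for $0<x<\chi(\l)^{-1/g}$ we have $h^1_{\I_p}(x\l)\ge1-\chi(\l)x^g>0$. Finally, if $\l$ is primitive then $d_1=1$, whence $\rho\le\chi(\l)^{-1/(g(g-1))}$.
\end{proof}

\section{Linear systems, and the size of the error term}

\begin{proof}[Proof of Corollary \ref{classical}]
Choose $\epsilon'>0$ such that $(1+\epsilon')^g<1+\epsilon$ and $(1-\epsilon')^g>1-\epsilon$. There are finitely many types of bounded degree. Hence, by Theorem \ref{generic}, apart from finitely many types item (1) of Theorem \ref{main} holds for all points of $A$, with $\epsilon'$ in place of $\epsilon$.

\noindent(a) We have $\I_W=\mu_b^*\I_p$ for some $p\in A$. The kernel and the cokernel of the map are $H^0$ and $H^1$ of $\mu_b^*\I_p\otimes L^a$. Therefore it is enough to take $x=a/b^2$, for which $\chi(\l)x^g=h^0(L^a)/b^{2g}$.

\noindent(b) We have $c_1(V)/\mathrm{rk}\,V=x\l$ for some rational $x>0$. By \cite{mukai} there is an isogeny $f$ such that $f^*V$ is a direct sum of line bundles of class $xf^*\l$. It follows that $h^0(V)/\mathrm{rk}\,V=\chi(\l)x^g$, and that $H^i(V\otimes\I_p)=0$ whenever $V^i(\I_p\langle x\l\rangle)=\emptyset$.

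\noindent(c) The hypothesis implies that $\beta(\l)\le(1+\epsilon')\chi(\l)^{-1/g}<1/(p+2)$. By Caucci's theorem (\cite{caucci}) this inequality implies property $(N_p)$.
\end{proof}

We conclude by showing that the error term cannot be removed. Lower bounds for $\beta(\l)$ coming from semihomogeneous bundles are due to Rojas (\cite{rojas}) and Alvarado-Pareschi (\cite{ap}). The following one is a simple instance of their idea.

\begin{proposition}\label{example}
Let $(A,\l)$ be any polarized abelian variety of dimension $g\ge2$ and type $(1,m,\dots,m,m(m+1))$. Then $\beta(\l)\ge1/m$. Consequently
\[\beta(\l)\,\chi(\l)^{1/g}\ge\Bigl(1+\frac1m\Bigr)^{1/g}\ge\bigl(1+\chi(\l)^{-1/g}\bigr)^{1/g}.\]
\end{proposition}
\begin{proof}
Multiplying by $m$ the first vector of a symplectic basis of the lattice of $A$, we get an isogeny $f:A'\rightarrow A$ of degree $m$ such that $f^*\l=m\,c_1(L')$, with $L'$ of type $(1,\dots,1,m+1)$. The bundle $V=f_*L'$ has rank $m$ and $h^0(V)=m+1$. Its total Chern class is $(1+\l/m)^m$. If $V$ were globally generated, the kernel of the evaluation map would be a line bundle with total Chern class $(1+\l/m)^{-m}$. This is impossible, because $\l^2\ne0$. Hence $H^1(L'\otimes f^*\I_p)=H^1(V\otimes\I_p)\ne0$ for some $p\in A$. Therefore $V^1(\I_p\langle\frac1m\l\rangle)\ne\emptyset$ and $\beta(\l)\ge1/m$. The last assertion follows from $\chi(\l)=m^{g-1}(m+1)$.
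\end{proof}

\end{document}
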